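\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\Eb}{\overline{\mathbb E}}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\title{\scshape An epidemic in a moving population has a single critical point in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
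Consider the susceptible/infected/removed epidemic in a Poisson cloud of independent random walks on $\Z^d$. Since susceptible particles move, the model has no known monotonicity. Grimmett and Li, and Dauvergne and Sly, asked whether epidemics of this kind nevertheless have a single critical removal rate separating survival from extinction. We prove this for sufficiently spread-out discrete-time walks in dimension $d\ge100$, at every density. We also show that the critical epidemic dies out and that the expected subcritical outbreak diverges with exponent $1$.
\end{abstract}

\section{Introduction}

The first thing one wants to know about a susceptible/infected/removed (SIR) epidemic is its threshold. When susceptible individuals stay put, the set of those ever infected is a percolation cluster \cite{Kuu}, and a threshold exists by monotonicity. This covers the frog model with removal \cite{AMP} and the delayed Brownian snails of Grimmett and Li \cite{GL}.

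Moving susceptibles change the picture. Without removal there is still a monotone coupling, and Kesten and Sidoravicius proved linear growth and a shape theorem \cite{KS05,KS08}. With removal, a particle that is infected earlier is also removed earlier, and it may miss a meeting at which it would have passed the disease on. Adding infection can thus destroy infection. For related growth models on suitable graphs, monotonicity really fails \cite{CS}.

The two ends of the phase diagram are understood. In one dimension, Hartarsky and Lichev \cite{HL} proved that Brownian snails with removal always die out. In dimension $d\ge2$, Dauvergne and Sly \cite{DS22} proved survival at small and extinction at large removal rates for random walks. For Brownian particles, extinction at large rates and low density is in \cite{GL}, and survival at small rates was recently proved by Sepehri and Afshar \cite{SA1}. None of this prevents survival and extinction from alternating at intermediate rates. The existence of a single critical value is Problem~C of \cite{GL} and is conjectured after Theorem~1.1 of \cite{DS22}. See \cite{SA2} for recent partial comparison principles.

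We prove that there is a single critical value for the discrete-time, spread-out version of the model in high dimensions. To our knowledge this is the first such result for an SIR epidemic with moving susceptibles. Spread-out models are the classical setting for mean-field critical behaviour \cite{HS,DP}, but the arguments for percolation rest on monotonicity and the van den Berg--Kesten inequality. We replace both by a game in which the rest of the epidemic acts as an adversary of bounded speed. Values of this game satisfy a product inequality (Lemma~\ref{lem:prod}), and the adversary turns out to gain almost nothing (Proposition~\ref{prop:main}).

Several ingredients are borrowed. The Poisson description of the unexplored particles appears in various forms in \cite{DS23,HL,SA2}. The tree-graph bound follows \cite{AN}, and the induction is a bootstrap in the spirit of \cite{HS,DP}. The change of measure in Lemma~\ref{lem:prod} resembles entropy proofs of Brascamp--Lieb inequalities \cite{CC}, and the count of disjoint pairs in Lemma~\ref{lem:loss} follows \cite{ET}. The slow auxiliary wave in Section~\ref{sec:surv} and the idea of encircling it come from \cite{SS,DS23,DS22}. Extinction at criticality uses the idea of \cite{HL} that a population which is often small must die.

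\subsection{The model}
Fix $d$, a density $\lambda>0$, a range $L\ge1$ and a removal probability $\alpha\in[0,1]$. At time $0$ each site of $\Z^d$ holds an independent Poisson number of susceptible particles with mean $\lambda$, and one infected particle is added at the origin. Each time step has three stages.
\begin{enumerate}
\item Susceptible particles sharing a site with an infected particle become infected.
\item Each infected particle is independently and permanently removed with probability $\alpha$.
\item Each particle makes an independent jump, uniform on $\{-L,\dots,L\}^d$.
\end{enumerate}
Let $I(t)$ be the number of infected particles after $t$ steps, and let $\theta(\alpha)=\P(I(t)>0\text{ for all }t)$.

\subsection{The results}
\begin{theorem}\label{thm:1}
Let $d\ge100$ and $\lambda>0$. For all sufficiently large $L$ there is $\alpha_c\in(0,1)$ such that
\[\theta(\alpha)>0\quad\text{if and only if}\quad\alpha<\alpha_c.\]
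Moreover, $\alpha_c\to\lambda/(1+\lambda)$ as $L\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:2}
In the same setting there are $c,C>0$ with the following properties for all $t\ge1$. At $\alpha=\alpha_c$ we have $1/2\le\E I(t)\le2$ and $\P(I(t)>0)\ge c/t$. For $\alpha>\alpha_c$,
\[\P(I(t)>0)\le Ce^{-c(\alpha-\alpha_c)t}\qquad\text{and}\qquad\frac c{\alpha-\alpha_c}\le\sum_{s\ge0}\E I(s)\le\frac C{\alpha-\alpha_c}.\]
\end{theorem}

\begin{remark}[Scope]
The range $L$ is fixed before $\alpha$, so the threshold is exact and not merely asymptotic. We have not optimised the dimension; the predicted upper critical dimension is $6$ \cite{DO}. The proof uses that particles have bounded speed, so the continuous-time models of \cite{GL,DS22} remain open. We also do not show that $\theta$ is monotone on $[0,\alpha_c)$.
\end{remark}

\section{The critical point}\label{sec:crit}
The plan is to compare the descendants of an infected particle with the epidemic that this particle would cause alone. Everything else is handed to an adversary who can block infections. Blocking can increase the number of descendants, but on balance it does so only where they are crowded. Crowding is rare and cannot be foreseen. An adversary of bounded speed must therefore wait nearby to exploit it, and its presence blocks more infections than it gains. This gives enough control to order the phases. Survival in the supercritical phase is proved in Section~\ref{sec:surv}.

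Throughout, $|\cdot|$ is the supremum norm, $B(x,r)$ is the corresponding ball, $p_n$ is the $n$-step transition function and $\delta=1/L$. Constants $c,C$ depend only on $d,\lambda$ unless indicated. The range $L$ is large, and $o(1)$ tends to $0$ as $L\to\infty$, uniformly in $\alpha$ and time. The number $\eps>0$ can be made arbitrarily small by increasing $L$; it may change between lines and constants may depend on it. If $(1+\lambda)(1-\alpha)<1/2$, then $\E I(t)\le2^{-t}$ and there is nothing to prove, so we assume the opposite.

\paragraph{A branching construction}
We represent an infected particle at a given time by a \emph{node} $v$ of a Galton--Watson tree, with a site $x_v$ and a time $t_v$. Each node has the following independent \emph{noise}. With probability $1-\alpha$ it has a child called its \emph{heir}. It has a Poisson number, with mean $\lambda(1-\alpha)$, of further children called \emph{candidates}. Each child $u$ has $t_u=t_v+1$ and a step $x_u-x_v$ with law $p_1$. Each candidate also carries a uniform variable $U\in[0,1]$ and a \emph{past}, which is a random walk $(X_i)_{i\ge0}$ from $x_v$, read as the space-time path $(X_i,t_v-i)$.

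Let $A$ be a multiset of space-time points or nodes. A candidate of $v$ is \emph{blocked} by $A$ if its past meets $A$ at some $i\ge1$, or if $U>1/(1+k)$, where $k$ is the multiplicity of $(x_v,t_v)$ in $A$, not counting $v$. Heirs are never blocked.

The \emph{free family} $F_v$ consists of $v$ and, recursively in time, of those children of its nodes that are not blocked by $F_v$. We write $F_v(s)$ for its nodes at time $s$, and omit $v$ when it is a root at $(0,0)$. Then $F$ has the law of the set of infected particles. Indeed, given the history of the infected particles, the susceptible trajectories form the original Poisson process with those that have met an infected particle deleted. The variables $U$ share the susceptibles at a site among the infected particles there. A node counts as one of its own descendants.

\paragraph{Families in an environment}
An \emph{environment} for $v$ consists of a number $\zeta\in[0,1]$ and a random multiset $O$ of space-time points, called \emph{obstacles}, on a space with a filtration $(\cF_n)$. We require that:
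\begin{itemize}
\item the noise of the time-$n$ descendants of $v$ is independent of $\cF_n$ and $\cF_{n+1}$-measurable;
\item the obstacles of time $n$ are finite in number and $\cF_{\max(n,t_v)}$-measurable;
\item every obstacle of time $n+1>t_v$ is within distance $L$ of an obstacle of time $n$.
\end{itemize}
As part of the noise, each child is independently \emph{marked} with probability $\zeta$. The family $E_v$ is defined like $F_v$, except that marked children are discarded and blocking is by $E_v+O$. The same definition with finitely many roots at a common time gives an \emph{epidemic}. The descendants of a node $u$ in an epidemic form the family $E_u$ in the environment obtained by adding to $O$ all the other nodes. We write $\Eb$ for the supremum of an expectation over all environments.

\begin{lemma}[Product inequality]\label{lem:prod}
Let $v_1,\dots,v_k$ be distinct nodes of an epidemic at time $n$. Let $S_i\ge0$ be a function of the noise below $v_i$ and of the environment of $v_i$, up to some finite time. Then
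\[\E\Big[\prod_iS_i\,\Big|\,\cF_n\Big]\le\prod_i\Eb S_i,\]
where the suprema may be restricted to the given $\zeta$ and the given obstacles up to time $n$.
\end{lemma}
\begin{proof}
Condition on $\cF_n$. We may assume that the $S_i$ are bounded and $Z=\E\prod S_i>0$. Let $\mathbb Q=Z^{-1}\prod S_i\cdot\P$. In each time step, reveal the noise below $v_1,\dots,v_k$ in turn, and then the rest of the next $\sigma$-algebra. The density of $\mathbb Q$ is the product of the successive ratios of its martingale, with $0/0=1$. Group these ratios as $D_1\cdots D_kD_0$ according to what is revealed.

Under the probability measure $\prod_{j\ne i}D_j\cdot\P$, the noise below $v_i$ keeps its conditional law, so $v_i$ is still in an environment. Hence $\E_{\mathbb Q}[S_i/D_i]\le\Eb S_i$. Also $\E_{\mathbb Q}[1/D_0]\le1$. The $k+1$ variables $1/D_0$ and $S_i/(D_i\Eb S_i)$ thus have $\mathbb Q$-mean at most $1$, and their product is the constant $Z/\prod\Eb S_i$. The inequality of arithmetic and geometric means shows that this constant is at most $1$.
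\end{proof}

\paragraph{The main estimate}
Fix an environment for the root, and put $Y=E\cap F$ and $O^+=O+(E\triangle F)$. A \emph{conflict} is a child of a node of $Y$ that is not blocked by $Y$, but is marked or blocked by $Y+O^+$. It is \emph{internal} if it has a past that meets $E\triangle F$ (starting point included), and \emph{external} otherwise. A child of a node of $Y$ is \emph{killed} if it lies in $F\setminus E$, and \emph{revived} if it lies in $E\setminus F$. The definitions give the following facts. Killed and revived nodes are conflicts, revived nodes are internal, and external conflicts are killed. Every node of $E\triangle F$ descends from a killed or revived node.

Let $\mu_s(x)$ be the mean number of nodes of $F(s)$ at $x$, and let $z_s=\E I(s)$. Let $W_s(B)$ be $\Eb$ of the number of nodes of $E(s)$ in $B$, and put $w_s(x)=W_s(\{x\})$ and $U_s=W_s(\Z^d)$. Note that $w_{s+s'}\le w_s*w_{s'}$ and $U_{s+s'}\le U_sU_{s'}$. Set
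\[T=T(\alpha)=\inf\{s:z_s\notin[1/4,4]\}\in\{1,2,\dots,\infty\}.\]
Since $(1-\alpha)z_s\le z_{s+1}\le(1+\lambda)z_s$, we have $c\le z_s\le C$ for $s\le T$.

\begin{proposition}\label{prop:main}
For every finite $t\le T$ the following hold.
\begin{itemize}
\item[(a)] In every environment, the mean number of conflicts up to time $t$ is at most $C$, and that of internal conflicts is at most $\delta$.
\item[(b)] For $s\le t$, the nodes of $F(s)$, each in the environment formed by the rest of $F$, have on average at most $\delta$ conflicts in total up to time $t$.
\end{itemize}
\end{proposition}

The bound on internal conflicts gives $U_s\le z_s+\delta\max_{s'<s}U_{s'}$. Therefore the proposition implies that, for $s+s'\le t$,
\begin{equation}\label{eq:close}
\Eb|E(s)\setminus F(s)|\le C\delta,\qquad U_s\le z_s+C\delta,\qquad\|\mu_{s+s'}-\mu_s*\mu_{s'}\|_1\le C\delta.
\end{equation}
The next lemma is proved in Appendix~\ref{app:A}. Let $\sigma_s^2$ be the variance of a coordinate under $\mu_s/z_s$.

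\begin{lemma}\label{lem:spread}
Assume \eqref{eq:close} up to some time $t\le T$. For $1\le r\le s\le t$ and $\vartheta>0$:
\begin{itemize}
\item[(i)] $\Eb\sum_{v\in E(s)}e^{\vartheta|x_v|/\sigma_s}\le C_\vartheta$;
\item[(ii)] $\sigma_s^2=(1+o(1))(\sigma_r^2+\sigma_{s-r}^2)$, and so $cLs^{1/2-\eps}\le\sigma_s\le CLs^{1/2+\eps}$;
\item[(iii)] the law of $x/\sigma_s$ under $\mu_s/z_s$ converges to the standard Gaussian as $s,L\to\infty$, uniformly in $\alpha$;
\item[(iv)] $W_s(B(y,\sigma_r))\le C_\vartheta(r/s)^{d/2-\eps}e^{-\vartheta|y|/\sigma_s}$.
\end{itemize}
\end{lemma}

We prove Proposition~\ref{prop:main} by induction. It is trivial for $t=0$. Let $1\le t\le T$, and assume (b) and the bound on internal conflicts for $t-1$. All constants below are independent of $t$. Submultiplicativity gives $U_s\le C$ for $s\le3t$. Using (iv) with $r=1$ followed by one uniform step, we get
\begin{equation}\label{eq:G}
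w_s(x)\le G_s(x):=CL^{-d}s^{-d/2+\eps}\exp\big(-|x|/(Ls^{1/2+\eps})\big),\qquad1\le s\le3t.
\end{equation}
The same bound holds for $p_s$ at all times, and for convolutions of boundedly many such kernels with total time $s$.

\paragraph{Few large families}
\begin{lemma}\label{lem:conc}
Let $1\le s\le3t$. In every environment, $\P(|E(s)|>ys)\le Ce^{-cy}$ and $\E|E(s)|^2\le Cs$.

Further, let $\Gamma\ge s$, and let $S_1,\dots,S_k$ be as in Lemma~\ref{lem:prod}, but real-valued and depending only on the next $s$ steps. Suppose that $|S_i|\le\max(\Gamma^3,Z_i)$, where $Z_i$ counts the nodes of $E_{v_i}\cup F_{v_i}$ and their children during these steps. Then, with conditional probability at least $1-Cke^{-c\Gamma}$,
\[\sum_iS_i\le\sum_i\Eb\big[S_i+|S_i|/\Gamma\big]+\Gamma^5.\]
\end{lemma}
\begin{proof}
Let $a_k=\max_{s'\le s}\Eb\binom{|E(s')|}k$. Decompose a set of $k\ge2$ nodes at their last common ancestor, and apply Lemma~\ref{lem:prod} to its children. This gives
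\[a_k\le Cs\sum_{i\ge2}C^i\sum_{k_1+\dots+k_i=k}a_{k_1}\cdots a_{k_i},\qquad a_1\le C.\]
Induction on partial sums yields $\sum_{k\ge1}a_k(c/s)^k\le C/s$. Thus $\E(1+c/s)^{|E(s)|}\le1+C/s$, and the first two claims follow.

In particular $\P(Z_i>\Gamma^3)\le Ce^{-c\Gamma}$. With $\tilde S_i=S_i\1_{|S_i|\le\Gamma^3}$ and $\vartheta=\Gamma^{-4}$, in every environment,
\[\E e^{\vartheta\tilde S_i}\le\exp\big(\vartheta\,\E[S_i+|S_i|/\Gamma]+Ce^{-c\Gamma}\big).\]
Conclude by Lemma~\ref{lem:prod} and Markov's inequality.
\end{proof}

\paragraph{Few encounters}
For a set of nodes $A$ and a node $u$, put
\[g(x,k)=\1_{(x,k)=(0,0)}+L^{-d}\big(1+|x|/L+\sqrt k\big)^{-80},\qquad\Psi^A(u)=\sum_{q\in A\setminus\{u\},\ t_q\le t_u}g(x_u-x_q,t_u-t_q).\]

\begin{lemma}\label{lem:pairs}
Let $u$ be a node of an epidemic $A$. Let $q$ range over its descendants and $q'$ over the other nodes of $A$, both up to time $t_u+3t$. Then
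\[\E\Big[\sum_{q,q'}\big(1+\max(t_q,t_{q'})-t_u\big)\,p_{|t_q-t_{q'}|}(x_q-x_{q'})\,\Big|\,\cF_{t_u}\Big]\le C\Psi^A(u).\]
If $q'$ is restricted to the descendants of a set $A'\subset A(t_u)\setminus\{u\}$, the bound is $C\Psi^{A'}(u)$. Moreover, $\Eb\sum_{v\in E(s)}\Psi^E(v)\le CL^{-d}$ for $s\le3t$.
\end{lemma}
\begin{proof}
Let $u'\neq u$ be a node at time $t_u$. Apply Lemma~\ref{lem:prod} to numbers of descendants at given sites. Descendants of $u$ and $u'$ after $i$ and $i'$ steps contribute at most $(1+k)(w_i*w_{i'}*p_{|i-i'|})(x_u-x_{u'})$, where $k=\max(i,i')$. For $k\ge1$ the convolution is bounded by $G_k$. A node that is $k_0\ge1$ steps earlier than $u$ contributes at most $\sum_i(1+i)G_{i+k_0}$. As $d\ge100$, both sums are at most $Cg$.

For the last claim, decompose a pair at its last common ancestor, $k\ge1$ steps before time $s$. There are at most $C$ such ancestors on average. For each time difference $k_0\le k$, each of them contributes at most $C\sum_xG_k(x)g(x,k_0)\le CL^{-d}k^{-30}$.
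\end{proof}

Let $u$ belong to a free family $G$, in the environment formed by the rest of $G$. By the lemma, its external conflicts have conditional mean at most $C\Psi^G(u)$, even when weighted by their time since $t_u$. By the induction hypothesis, for $s\le t-1$,
\begin{equation}\label{eq:value}
\E\big[|(E_u\triangle F_u)(t_u+s)|\,\big|\,\cF_{t_u}\big]\le C(\Psi^G(u)+\delta).
\end{equation}

\paragraph{Crowded places are rare}
Let $R_*$ be the least power of $2$ above $L^{1/100}$. In this section $R$ ranges over the powers of $2$ with $R\ge R_*$. A point $(x,n)$ is \emph{$R$-crowded} if $F(s)$ has more than $R^{12}$ nodes in $B(x,L\sqrt R)$ for some $s\in[n-R,n]$. Let $\rho(x,n)$ be the least $R$ such that the point is not crowded at any scale $R'\ge R$. A node $j$ is \emph{good} if $\rho(j):=\rho(x_j,t_j)=R_*$, and \emph{bad} otherwise.

Summing over scales shows that a child $u$ of $j$ satisfies
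\begin{equation}\label{eq:child}
\E[\Psi^F(u)\mid\cF_{t_j}]\le CL^{-d}\rho(j)^{13}.
\end{equation}
Here we average over the step of $u$, which handles the indicator in $g$. As the step is independent of the rest of the noise and the candidates are Poisson, \eqref{eq:child} also holds for a child conditioned on its past, its variable $U$ and its mark.

\begin{lemma}\label{lem:crowd}
Let $n\le t$ and $n'=\max(n-R^2,0)$. For $j'\in F(n')$, the conditional mean, given $\cF_{n'}$, of the number of descendants $j\in F(n)$ of $j'$ with $\rho(j)=2R$ is at most $Ce^{-cR^2}$. This remains true if one extra candidate is given, at a fixed time $s_1\in[n',n)$, to a node chosen using $\cF_{s_1}$.
\end{lemma}
\begin{proof}
There are at most $R^C$ possible sites $x$, and if $\rho(x,n)=2R$ then at most $R^C$ nodes sit at $(x,n)$. So it suffices to bound $\P(\rho(x,n)=2R\mid\cF_{n'})$. On this event, $B=B(x,L\sqrt R)$ holds more than $R^{12}$ nodes at some time $s\in[n-R,n]$. They descend from nodes of time $n'$ within distance $2LR^2$ of $x$. There are at most $CR^{48}$ of these, since larger scales are not crowded.

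If $n'>0$, each of them has on average at most $CR^{d/2}(R^2)^{-d/2+\eps}$ descendants in $B$ at time $s$, by \eqref{eq:G}. If $n'=0$, there is a single ancestor. In both cases the total mean is at most $C$, and Lemma~\ref{lem:conc} with $\Gamma=R^2$ bounds the count by $CR^{10}$ with the required probability.

With an extra candidate and $s>s_1$, first apply Lemma~\ref{lem:conc} to $\sum_{v\in F(s_1+1)}W_{s-s_1-1}(B-x_v)$, which has the same bound on its mean. The extra node adds at most $C$ to this sum. Then apply Lemma~\ref{lem:conc} again from time $s_1+1$.
\end{proof}

\paragraph{The environment cannot aim at crowded places}
Let $\omega\ge1$ be a function on $\{0,\dots,t\}$ with $\omega(0)=\omega(t)=1$ and $|\omega(n+1)-\omega(n)|\le1$. Only $\omega=1$ is needed for the induction. Write
\[\langle f\rangle=\E\sum_{j\in Y,\ t_j<t}\omega(t_j)f(j).\]
Let $h(j)$ be the conditional mean, given $\cF_{t_j}$, of the number of conflicts among the children of $j$, and let $\cC=\langle h\rangle$. Marked heirs are conflicts, so $\zeta\langle1\rangle\le C\cC$.

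\begin{lemma}\label{lem:aim}
In every environment, the conflicts $u$ up to time $t$ satisfy $\E\sum_u\omega(t_u-1)\Psi^F(u)\le\delta^2(1+\cC)$.
\end{lemma}
\begin{proof}
By \eqref{eq:child}, the left side is at most $CL^{-d}\langle\rho^{13}h\rangle$. Good nodes contribute at most $\delta^3\cC$, so we must treat the bad ones.

Let $\gamma(y,n)$ be the probability that a past started from $(y,n)$ avoids $Y$ and meets $O^+$, both at times before $n$. For $j\in Y(n)$ and integer $r\ge1$, let $I_r(j)$ indicate that $O^+$ has a point of time $n$ in $B(x_j,Lr)$. We measure the presence of the environment near $j$ by
\[J_r(j)=\sum_{y\in B(x_j,Lr)}\gamma(y,n),\qquad\pi_r(j)=\min\big(1,I_r(j)+J_r(j)\big),\qquad\Pi(j)=\sum_{r\ge1}e^{-\sqrt r}\pi_r(j).\]
Then $h\le C(\Pi+\zeta)$. It therefore suffices to show that $\cD:=\langle\1_{\rm bad}\,e^{\rho}(\Pi+\zeta)\rangle\le1+\cC$.

\emph{Step 1: presence near bad nodes requires earlier presence.} Take $n,n'$ as in Lemma~\ref{lem:crowd}, a node $j'\in Y(n')$, and $r'=r+2R^2$. Summing over the descendants $j\in Y(n)$ of $j'$ with $\rho(j)=2R$, we claim that
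\begin{equation}\label{eq:step1}
\E\Big[\sum_j\pi_r(j)\,\Big|\,\cF_{n'}\Big]\le Ce^{-cR^2}\big(\pi_{r'}(j')+\zeta r^C\big).
\end{equation}
If $\pi_{r'}(j')=1$, this is Lemma~\ref{lem:crowd}. Otherwise the cone
\[\cU=\{(y,s):n'\le s\le n,\ |y-x_{j'}|\le L(r'-s+n')\}\]
has no point of $O^+$ at time $n'$. A point of $O^+$ either is a killed or revived node, or lies within distance $L$ of a point of $O^+$ one step earlier. So $\cU$ stays free of $O^+$ until a node with parent in $\cU$ is killed or revived. If this does not happen up to time $n$, then $I_r(j)=0$ and $J_r(j)\le J_{r'}(j')$, and Lemma~\ref{lem:crowd} applies. If it does, the first such node is of one of two kinds.
\begin{itemize}
\item It is a marked node of $F$. Marks are independent of $F$. When $\rho(j)=2R$, there are at most $(rR)^C$ nodes of $F$ with parent in $\cU$ up to time $n$. This case gives the term $\zeta r^C$.
\item It is a candidate, not blocked by $Y$, whose past meets $O^+$ before time $n'$. Given $\cF_s$, such candidates of the nodes of $Y(s)$ in $\cU$ form a Poisson process. Its mean is at most $\lambda J_{r'}(j')$, because the variables $U$ share each site among its nodes. By the Mecke formula and the second part of Lemma~\ref{lem:crowd}, this case contributes at most $CR^2J_{r'}(j')e^{-cR^2}$.
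\end{itemize}
This proves \eqref{eq:step1}. Now $e^{-\sqrt r}\le e^{2R}e^{-\sqrt{r'}}$ and $\omega(n)\le(1+R^2)\omega(n')$, and each $n'$ corresponds to at most $R^2+1$ times $n$. Summing over $r$, $n$ and $R$, and using Lemma~\ref{lem:crowd} directly for the term $\zeta$, we get
\begin{equation}\label{eq:bad}
\cD\le e^{-cR_*^2}\big(\langle\Pi\rangle+\cC\big).
\end{equation}

\emph{Step 2: presence near good nodes causes conflicts.} We claim that
\begin{equation}\label{eq:good}
\langle\1_{\rm good}\,\pi_r\rangle\le L^Ce^{Cr^{1/5}}(1+\cC+\cD).
\end{equation}
Let $\tau=r^2+\tau_0$, for a large constant $\tau_0$. Nodes with $t_j\ge t-\tau$ contribute at most $C\tau^2$, so we consider $n=t_j<t-\tau$. We use repeatedly that, at a given time, a ball of radius $Lr$ holds at most $Lr^C$ good nodes.

Call a point $(y,n)\in O^+$ \emph{visible} if $Y(s)$ has at most $R^{13}$ nodes in $B(y,L\sqrt R)$ for all $R$ and all $s\in[n-R,n]$. A past from such a point avoids $Y$ before time $n$ with probability at least $1/2$, and at most $L$ nodes of $Y$ sit at the point. Let $P(y,n)$ be the probability that an independent forward walk from $(y,n)$ meets $Y$ during $[n,n+\tau]$. Then, pathwise,
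\begin{equation}\label{eq:ghost}
\sum_{s=n}^{n+\tau}\sum_{q\in Y(s)}h(q)\ge\frac cL\sum_y\big(\gamma(y,n)+\1_{(y,n)\text{ visible}}\big)P(y,n).
\end{equation}
Indeed, reverse the walk at its first meeting with $Y$ and continue it with a past from $(y,n)$. This gives a past that avoids $Y$ and meets $O^+$, hence a conflict. If a visible point itself holds $k\ge1$ nodes of $Y$, the variables $U$ produce conflicts there at total rate at least $c/(k+1)$.

Let $j\in Y(n)$ be good. Apply \eqref{eq:child}, \eqref{eq:value} and Lemma~\ref{lem:spread}(i) to its heir, and use the second moment bound of Lemma~\ref{lem:conc}. With conditional probability at least $c/\tau$, the node $j$ has a descendant in $F(n+\tau)$ within distance $L\tau^{11/20}$. On this event, either a node on the line from $j$ to that descendant is killed, or the descendant is in $Y$. In the second case, the Gaussian lower bound on $p_\tau$ gives $P(y,n)\ge L^{-d}e^{-C\tau^{1/10}}$ for all $y\in B(x_j,Lr)$. A killed node has at most $\tau$ ancestors in the preceding $\tau$ steps. Summing over $j$ and using \eqref{eq:ghost}, we see that $J_r$ and the visible points contribute at most $L^Ce^{Cr^{1/5}}\cC$ to \eqref{eq:good}.

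Finally, suppose that $(y,n)\in O^+$ is within $Lr$ of the good node $j$ and is not visible, as witnessed by $R$ and $s$. Since $R^{13}>(4R)^{12}$ and $j$ is good, we have $R<r^2$. Any $q\in Y(s)$ in $B(y,L\sqrt R)$ is $4R$-crowded, hence bad. Trace $(y,n)$ back through $O^+$. Either we reach a conflict after time $s$, or $I_{2R}(q)=1$, in which case $e^{\rho(q)}\Pi(q)\ge1$. This conflict, or the node $q$, is within $3r^2$ steps and distance $3Lr^2$ of $j$, so it is charged by at most $CLr^C$ good nodes. This proves \eqref{eq:good}.

Summing \eqref{eq:good} over $r$ gives $\langle\Pi\rangle\le L^C(1+\cC+\cD)$. Since $R_*\ge L^{1/100}$ and $\cD<\infty$, \eqref{eq:bad} gives $\cD\le1+\cC$.
\end{proof}

\paragraph{Closing the induction}
Let $\cC_{\rm int}$ be the part of $\cC$ due to internal conflicts. The past of such a conflict meets a descendant of a killed or revived node $u$, and its parent descends from $Y(t_u)\subset F$. Apply Lemma~\ref{lem:pairs} in $F$ if $u$ is killed, and in $E$ if $u$ is revived. With Lemma~\ref{lem:aim}, this gives
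\begin{equation}\label{eq:int}
\cC_{\rm int}\le C\delta^2(1+\cC).
\end{equation}
Take $\omega=1$. By \eqref{eq:value}, a killed node $u$ has conditionally at least $1/4-C(\Psi^F(u)+\delta)$ descendants in $F(t)$ on average. Different killed nodes have disjoint descendants. So the mean number of killed nodes is at most $Cz_t+C\delta^2(1+\cC)$. Every conflict is killed or internal, whence $\cC\le C$ and $\cC_{\rm int}\le C\delta^2\le\delta$. This is (a).

For (b), a node $v\in F(s)$ has conditionally at most $C\Psi^F(v)+C\delta^2$ conflicts on average, and we sum using the last claim of Lemma~\ref{lem:pairs}. This proves Proposition~\ref{prop:main}. All the lemmas above now hold for every finite $t\le T$.

\paragraph{A single critical point}
Call $\alpha$ \emph{critical} if $T=\infty$. Otherwise call it \emph{supercritical} if $z_T>4$, and \emph{subcritical} if $z_T<1/4$.

\begin{proposition}\label{prop:surv}
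If $\alpha$ is supercritical, then $\theta(\alpha)>0$.
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}, given Proposition~\ref{prop:surv}]
By \eqref{eq:close}, $z_{s+s'}=z_sz_{s'}+O(\delta)$ for $s+s'\le T$. Hence, for all $s\le T$, we have $z_s\ge1-C\delta$ in the supercritical case and $z_s\le1+C\delta$ in the subcritical case. Both bounds hold in the critical case, by repeated doubling of $s$. As each $z_s$ is continuous in $\alpha$, the supercritical and the subcritical values form relatively open sets. In the subcritical case $U_T\le1/2$, so
\begin{equation}\label{eq:decay}
z_s\le U_s\le2\cdot2^{-\lfloor s/T\rfloor}\qquad\text{for all }s.
\end{equation}

Let $\alpha<\alpha'$, and write $z'$ for the means at $\alpha'$. The epidemic at $\alpha'$ is the family $E$ at $\alpha$ with $O=\varnothing$ and $\zeta=(\alpha'-\alpha)/(1-\alpha)$. If $\alpha$ is subcritical, then so is $\alpha'$, by \eqref{eq:decay}. Suppose that $\alpha$ is critical. Then $z'_s\le1+C\delta$ for all $s$. Counting marked heirs in Proposition~\ref{prop:main}(a) gives
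\[\zeta\sum_{s<t}(z'_s-C\delta)\le C\qquad\text{for all }t.\]
So $\alpha'$ is subcritical and $T(\alpha')\le C/(\alpha'-\alpha)$. All external conflicts are now marks, so we also have $z'_t\ge z_t-C(\delta+\zeta t)$.

It follows that there is exactly one critical value $\alpha_c$, that smaller values are supercritical, and that larger ones are subcritical. For bounded $s\le T$ we have $z_s=((1+\lambda)(1-\alpha))^s+o(1)$. This shows that both phases occur and that $\alpha_c\to\lambda/(1+\lambda)$. The bounds for $\alpha>\alpha_c$ follow from \eqref{eq:decay} and the comparison with $\alpha_c$.

At $\alpha_c$ we have $\E I(t)\in[1/2,2]$, and Lemma~\ref{lem:conc} gives $\P(I(t)>0)\ge c/t$. By Fatou's lemma, $\liminf I(t)<\infty$ almost surely. Whenever $I(t)\le k$, the epidemic ends in the next step with conditional probability at least $(\alpha e^{-\lambda})^k$. Hence $\theta(\alpha_c)=0$.
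\end{proof}

\section{Proof of Proposition~\ref{prop:surv}}\label{sec:surv}
A supercritical epidemic multiplies by about $4$ every $T$ steps while it is sparse. Once it is dense, it creates a shortage of susceptibles that diffuses ahead of it. We first show that the density stays bounded. We then show that a well-populated block at the leading edge is very likely to populate its neighbours. Finally we show that the epidemic gets around the rare failures.

Fix a supercritical $\alpha$. The proof needs the exact diffusive scale, which is established in Appendix~\ref{app:A}.

\begin{lemma}\label{lem:exact}
For $1\le s\le T$ we have $\sigma_s^2=(1+o(1))sL^2/3$.
\end{lemma}

So we may replace $\sigma_s$ by $L\sqrt s$ in Lemma~\ref{lem:spread}(i) and (iv), and the exponential in \eqref{eq:G} by $e^{-4|x|/(L\sqrt s)}$. A \emph{period} is $T$ steps. Put
\[\La=LT,\qquad\ell=L\sqrt T,\qquad V=\ell^d/T^2\ge\La^{48},\qquad N=\La^{10},\qquad\Delta=\La^{25}.\]
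Let $r=1$ if $T\le L$, and $r=\lceil T^{1/3}\rceil$ otherwise. We write \emph{w.o.p.} for ``with probability at least $1-\exp(-\La^c)$''. Union bounds over $\La^C$ choices are implicit, and Lemma~\ref{lem:conc} is used with $\Gamma=\La$.

\paragraph{Bounded density}
A \emph{window} is an epidemic run for $3\Delta$ steps, either from the original initial state or from a \emph{tame} one. In a tame state the history is arbitrary. The current nodes lie in a ball of radius $20L\Delta$, with at most $K_0L^dT$ of them in any ball of radius $L$, where $K_0$ is a large constant. A time is \emph{regular} if it is at least $\La^2$ steps after a tame start. For the original start, all times are regular. Until the last paragraph of this section we work in a window. Let $m(x,s)=\sum_ve^{-|x_v-x|/\ell}$, summed over the nodes of time $s$.

\begin{lemma}\label{lem:dens}
There is a constant $K$ such that w.o.p., for all regular $s$, all $x$ and all $1\le n\le T$:
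\begin{itemize}
\item[(i)] no site holds more than $\La$ nodes at time $s$;
\item[(ii)] $m(x,s+n)\le Cm(x,s)+\La^5$;
\item[(iii)] $B(x,L\sqrt n)$ holds at most $C(n/T)^{d/2-1/4}m(x,s-T)+\La^5$ nodes at time $s$;
\item[(iv)] $m(x,s)\le KV$.
\end{itemize}
\end{lemma}
\begin{proof}
The nodes are among the initially infected particles and a Poisson cloud of density at most $\lambda$, all walking independently. This gives (i), and also $m\le CT\ell^d=CT^3V$. Items (ii) and (iii) follow from Lemmas~\ref{lem:spread} and~\ref{lem:conc}, and (ii) holds from the start. It remains to prove (iv) when $T$ exceeds a large constant $T_1$, in which case $\alpha\ge c$.

Let $\bar m(s)=\max_xm(x,s)$. It suffices to show that $\bar m(s+3T)\le\max(\bar m(s)/2,KV)$ w.o.p. Suppose that $\Sigma=m(x,s+3T)$ exceeds the right side. By (ii), $c\Sigma\le m(x,n)\le\bar m(n)\le C\Sigma$ for $s\le n\le s+3T$.

If $(y,n)$ holds a node, let $b(y,n)$ be the probability that a past from $(y,n)$ meets no earlier node. Otherwise let $b(y,n)=0$. The number of unblocked candidates at $(y,n)$ is Poisson with mean $\lambda(1-\alpha)b(y,n)$, and a step changes a weight in $m$ by a factor of at most $e^{1/\sqrt T}$. So w.o.p.
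\[m(x,n+1)\le(1-\alpha/2)m(x,n)+C\sum_yb(y,n)e^{-|y-x|/\ell}+\La^2.\]
Sum over $s\le n<s+T$. The sites beyond distance $C_1\ell$ contribute at most $Ce^{-C_1/2}T\Sigma$. Hence $\sum_n\sum_{y\in B(x,C_1\ell)}b(y,n)\ge cT\Sigma$ for a large constant $C_1$. Fix a large constant $J$, and decompose a past according to the earliest node it meets. If $T_1$ is large in terms of $J$, a past from any point of $B(x,3J\ell)$ at time $s+2T$ meets an earlier node with probability at least $c_JT\Sigma/\ell^d\ge c_JK/T$.

Consider a node $v$ of time $s+2T$ in $B(x,J\ell)$, in any environment with this history. Consider a node $j$ of $E_v\cap F_v$, between $T/2$ and $T$ steps later, that lies in $B(x,2J\ell)$ and has $\Psi^{F_v}(j)\le c$. With probability at least $1/2$, a past from $j$ avoids $F_v$ and is in $B(x,3J\ell)$ at time $s+2T$. So $h(j)\ge c_JK/T$. By Lemmas~\ref{lem:spread} and~\ref{lem:pairs}, the other nodes of $F_v$ number at most $C(\delta+e^{-J})$ per step on average. There are at most $C$ conflicts on average. So at some step of this half-period, $E_v$ has mean size at most $C_J/K+C(\delta+e^{-J})$, and the same bound holds at time $s+3T$ up to a constant factor.

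There are at most $CJ^d\Sigma$ such nodes $v$. The other nodes of time $s+2T$ contribute at most $Ce^{-J/2}\Sigma$ to the mean of $m(x,s+3T)$. By Lemma~\ref{lem:conc}, choosing $J$ and then $K$ large gives $m(x,s+3T)<\Sigma$, a contradiction.
\end{proof}

\paragraph{The shortage of susceptibles}
Define
\[H(x,s)=T\,\P\big(\text{a past from $(x,s)$ meets a node at a time $\le s-r$}\big)+V^{-1}\max_{s-3T\le s'\le s}m(x,s').\]
Here the nodes are held fixed and include those before the window.

\begin{lemma}\label{lem:heat}
Assume the conclusions of Lemma~\ref{lem:dens}, and that the $2\La^{23}$ periods before $s$ are regular. Suppose that for each $k\ge0$, at all times in $[s-(k+3)T,s-kT]$, every ball of radius $\ell$ centred at distance less than $\varrho_k\ell$ from $x_0$ holds at most $\nu_kV$ nodes. Suppose also that $\nu_k=0$ and $\varrho_k\ge k^{3/4}$ for $k\ge\La^{23}$. Then, for all $x$,
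\[H(x,s)\le e^{|x-x_0|/\ell}\Big(o(1)+C\sum_{k\ge0}\big(\nu_k+e^{-c\varrho_k/\sqrt{k+1}}\big)\Big).\]
\end{lemma}
\begin{proof}
For $k<\La^{23}$, the hypothesis and (iv) give $m(x',\cdot)\le CV(\nu_k+\min(1,e^{(|x'-x_0|/\ell-\varrho_k)/2}))$ in the $k$th time range. Bound the probability of meeting a node by the sum of $p_n$ over the nodes $n$ steps back, and use $p_n(y)\le C(L\sqrt n)^{-d}e^{-|y|/(L\sqrt n)}$. For $n>T$ this gives the stated terms. For $r\le n\le T$ use (iii). Its additive error contributes at most $CT\La^5L^{-d}r^{1-d/2}=o(1)$. To meet a node of range $k\ge\La^{23}$, the past must be outside the empty ball at that time. These events have total probability $e^{|x-x_0|/\ell}o(1/T)$.
\end{proof}

\paragraph{Few losses}
\begin{lemma}\label{lem:loss}
Let $s-3T$ be regular, $1\le n\le T$, and let $\eta_0$ be a constant. Let $X^-$ be a set of nodes of time $s-r$, and $X$ a set of their descendants of time $s$, each chosen using the history so far. Let $\cH$ be the event that the conclusions of Lemma~\ref{lem:dens} hold up to time $s+n$, and that
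\[H(x,s')\le\eta_0e^{|x-x_v|/\ell}\qquad\text{for all }v\in X^-,\ x\in\Z^d,\ s'\in[s-r,s+n].\]
Let $Z$ count the nodes of $\bigcup_{v\in X}F_v(s+n)$ that are not in the epidemic, and put $\eta=C(\eta_0n/T+\eta_0T^{-1/2}+\delta)$. Then $\E[Z\1_\cH\mid\cF_{s-r}]\le\eta|X^-|$, and w.o.p. $Z\1_\cH\le\eta|X^-|+\La^8$.
\end{lemma}
\begin{proof}
A killed node has at most $C$ descendants at time $s+n$ in $F_v$ on average. By Proposition~\ref{prop:main}(a), the contribution of $v\in X$ to $Z$, minus $C$ times its number of external conflicts, has mean at most $C\delta$ in every environment. Lemma~\ref{lem:conc} applies to these differences, and to $|X|$.

The external conflicts are conditionally Poisson at each step, with total compensator at most $\lambda(P_1+P_2+P_3)$, where the $P_i$ are defined below. W.o.p. their number is at most twice the compensator plus $\La$. It thus suffices to bound the $P_i$ on $\cH$, both in mean and w.o.p. For the bound in mean, we count only the conflicts that occur before $\cH$ fails.

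Let $q$ range over the descendants of $X^-$ at times in $[s,s+n)$, and let $P_1=T^{-1}\sum_qH(x_q,t_q)$. Let $q'$ range over the nodes with $0\le t_q-t_{q'}<r$ that do not descend from the time-$s$ ancestor of $q$. Let $P_2$ and $P_3$ be the sums of $p_{t_q-t_{q'}}(x_q-x_{q'})$ over the pairs that, respectively, do and do not have the same ancestor at time $s-r$.

On $\cH$, a descendant $q$ of $v\in X^-$ has $H(x_q,t_q)\le\min(CT,\eta_0e^{|x_q-x_v|/\ell})$. So $v$ contributes at most $C\eta_0n/T$ to $P_1$ on average. It contributes at most $CL^{-d}$ to $P_2$ on average, by Lemma~\ref{lem:pairs}, and at most $\La^5$ w.o.p., by Lemma~\ref{lem:dens}(i). Lemma~\ref{lem:conc}, applied after truncating and dividing by $\La^2$, handles both sums.

Write $P_3=\sum P_{vv'}$, over $v\in X^-$ and nodes $v'\ne v$ of time $s-r$. Each $P_{vv'}$ is a sum, over space-time points, of products of a function of the family of $v$ and a function of the family of $v'$. By Lemma~\ref{lem:prod}, if the pairs $(v_i,v_i')$ are disjoint, then
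\[\E\Big[\prod_iP_{v_iv_i'}\,\Big|\,\cF_{s-r}\Big]\le\prod_i\bar P_{v_iv_i'},\qquad\text{where}\quad\bar P_{vv'}=r\sum_{k=r}^{3T}G_k(x_v-x_{v'}).\]
By Lemma~\ref{lem:dens}(iii) and the bound on $H$ at time $s-r$,
\[\sum_{v'}\bar P_{vv'}\le Cr\sum_{k=r}^{3T}k^\eps\big((k/T)^{-1/4}\eta_0T^{-2}+\La^5L^{-d}k^{-d/2}\big)\le C\eta_0T^{-1/2}+\delta.\]
So $\bar P=\sum\bar P_{vv'}\le\eta|X^-|$, which bounds the mean of $P_3$. W.o.p. on $\cH$, the terms involving any one node of time $s-r$ sum to at most $C\La^5$. If moreover $P_3\ge2\bar P+\La^7$, the sum of $\prod_iP_{v_iv'_i}$ over ordered $\La$-tuples of disjoint pairs is at least $(2\bar P+1)^\La$. Its mean is at most $\bar P^\La$, so this has probability at most $2^{-\La}$.
\end{proof}

We also need pairs $(X^-,X)$ to start from. Suppose that a box holds $\nu\ge N$ nodes at time $s$. Then w.o.p. there is such a pair with
\begin{equation}\label{eq:start}
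|X|\ge c\nu,\qquad|X^-|\le C|X|,
\end{equation}
within distance $L+o(\ell)$ of the box and within $1+o(T)$ steps of $s$. If $T\le L$, take the nodes in the box and their heirs. If $T>L$, count the nodes at time $s-ir$ in the box enlarged by $iLr$. These counts are at most $\La^C$, so for some $i\le C\log\La$ the next count is at most twice the current one. Take the two sets corresponding to the first such $i$.

\paragraph{Sparse lines do not travel far}
Partition $\Z^d$ into cubic \emph{blocks} $\cB_y$, $y\in\Z^d$, of side $A\ell$ and centre $A\ell y$. The constant $A\ge1$ is chosen below. A block is \emph{touched} once it has held at least $N$ nodes at one time. Put $k_*=\La^{19}$.

\begin{lemma}\label{lem:line}
There is a constant $\eta_0>0$ with the following property. Let $v$ be a node with $t_v-3T$ regular. W.o.p. the following three statements do not all hold:
\begin{itemize}
\item $v$ has a descendant $k_*$ periods later;
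\item during the next $k_*+\La$ periods, no block meeting $B(x_v,\La^{20}\ell)$ is touched;
\item during these periods, $H(x,\cdot)\le\eta_0e^{|x-x_0|/\ell}$ for all $x$ and all $x_0\in B(x_v,\La^{20}\ell)$.
\end{itemize}
Moreover, the original epidemic touches a block within $k_*+\La$ periods with probability at least $\La^{-10}$.
\end{lemma}
\begin{proof}
The descendants of $v$ stay in $B(x_v,\La^{20}\ell)$ during this time. Let $a_k$ be their number after $k$ periods. For $k\ge1$, apply Lemma~\ref{lem:loss} with $n=T$, taking for $X$ all these descendants and for $X^-$ all descendants $r$ steps earlier. Since $z_T>4$ and $\eta$ is small, the variable
\[\xi_k=\sum_{q\in X}|F_q(t_q+T)|-Z\1_\cH-3a_k+a_{k-1}/10\]
has non-negative conditional mean given the history up to period $k-1$. On $\cH$ we have $\xi_k\le a_{k+1}-3a_k+a_{k-1}/10$. W.o.p. on $\cH$ we also have $a_{k+1}\ge3a_k-a_{k-1}/10-2\La^8$.

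Suppose that the three statements hold. If $a_k$ reaches $\La^9$ for some $k\le k_*$, then from the first such $k$ it at least doubles in every period, and a block is touched. So $1\le a_k<\La^9$ for all $k\le k_*$, which gives $\sum_{k<k_*}\xi_k\le-k_*/2$. But w.o.p. $|\xi_k|\le C\La^9$ whenever $a_{k-1}<\La^9$. Azuma's inequality, applied to the truncated variables for even and odd $k$ separately, shows that w.o.p. the sum exceeds $-\La^{18+2/3}$. This is a contradiction.

For the original epidemic, Lemma~\ref{lem:heat} with $\nu_k=CN/V$ for $k<\La^{23}$ shows that $H=o(1)$ until a block is touched. Let $\varsigma$ be the first $k$ with $a_k\ge\La^9$ or $k=k_*$. W.o.p. the population is at most $C\La^9<N$ up to period $\varsigma+1$, so $\cH$ holds for all $k\le\varsigma$. Optional stopping gives
\[0\le\E\sum_{k=1}^\varsigma\xi_k\le\E[a_{\varsigma+1}+1/10-a_1]+o(1).\]
As $\E a_1>4$, we get $\P(a_{\varsigma+1}>0)\ge c\La^{-9}$. On this event $a_\varsigma\ge\La^9$ or $a_{k_*}>0$. In either case, outside an event of probability $\exp(-\La^c)$, a block is touched.
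\end{proof}

\paragraph{The leading edge advances}
Let $M'$ be a large integer constant, $\kappa=100M'$ and $D=\La^{22}$. Call $(y,t)$ \emph{fresh} if every block $\cB_x$ is untouched before time $t-\kappa|x-y|T$, and holds no node before time $t-(D+\kappa|x-y|)T$. A \emph{failure} at $(y,t)$ is the event that $(y,t)$ is fresh and one of the following holds:
\begin{itemize}
\item[(I)] $\cB_y$ holds at least $N$ nodes at time $t$, but some $\cB_{y'}$ with $|y'-y|=1$ is untouched at time $t+M'T$;
\item[(II)] $\cB_y$ holds a node at time $t-DT\ge k_*T$.
\end{itemize}

\begin{lemma}\label{lem:fail}
There are constants $A\le M'$ such that w.o.p. there is no failure in the middle third of a window. For the original start, the same holds in the first third.
\end{lemma}
\begin{proof}
In case (II), let $v$ be the ancestor of the node, $k_*$ periods earlier. By freshness, Lemma~\ref{lem:heat} applies at all the points and times in Lemma~\ref{lem:line}, with $\varrho_k=(D+k)/(2\kappa)$ and $\nu_k=CN/V$ for $k<\La^{23}$. The resulting bound is $o(1)$, and no nearby block is touched. So Lemma~\ref{lem:line} excludes (II).

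Consider case (I), and let $x_0$ be the centre of $\cB_y$. We choose constants in the order $M,A,R_1,M',R_2$.

\emph{Step 1: there is no dense region nearby.} We claim that w.o.p. no ball of radius $\ell$, centred at distance $\varrho\ell\le R_2\ell$ from $x_0$, holds $V/\La$ nodes at a time in
\[[\,t-3\kappa R_2T,\ t+(M'-3\varrho-7A)T\,].\]
We show that such a population would touch $\cB_{y'}$ within $3\varrho+7A$ periods. By freshness, Lemma~\ref{lem:heat} applies up to time $t+M'T$, with $\varrho_k=k/(2\kappa)$ for $k\ge10\kappa$ and $\varrho_k=0$ otherwise. So the bound on $H$ in Lemma~\ref{lem:loss} holds for nodes within $(R_2+3A)\ell$ of $x_0$, with a constant $\eta_0=\eta_0(\kappa,R_2)$.

Let $n=\lfloor\eps_0T\rfloor$, with $\eps_0$ small in terms of $\eta_0$, and suppose first that $T\ge T_0$, a large constant. Some ball of radius $L\sqrt n$ holds a constant fraction of the population. Applying \eqref{eq:start} to it gives a pair $(X^-,X)$ with $X$ in a ball of radius $2L\sqrt n$. Move the centre of this ball by $L\sqrt n$ towards the centre of $\cB_{y'}$. By Lemmas~\ref{lem:spread}(iii) and~\ref{lem:conc} and the bound $z_n\ge1/2$, the independent families $F_v$, $v\in X$, put at least $c|X|$ nodes in the new ball after $n$ steps. Here $c$ does not depend on $\eps_0$. By Lemma~\ref{lem:loss}, at least half of them are in the epidemic. They form the new $X$. The new $X^-$ consists of the descendants of the old $X$ that are within distance $Lr$ of the new ball $r$ steps earlier, and there are at most $C|X|$ of them. After boundedly many repetitions, lasting at most $\varrho+2A$ periods, $\cB_{y'}$ holds a constant multiple of $V/\La$ nodes, which exceeds $N$.

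If $T<T_0$, each of the particles independently avoids removal and walks into $\cB_{y'}$ in $\lceil2(\varrho+2A)\sqrt T\rceil$ steps, with probability bounded below uniformly in $L$. The conclusion is the same.

\emph{Step 2: the shortage is small.} For $s\in[t-2T,t+(M+1)T]$, apply Lemma~\ref{lem:heat} again. For $k\le2\kappa R_2$, Step 1 allows $\nu_k=1/\La$ and $\varrho_k=\min(R_2,(k+M'/2)/3)$. For larger $k$, freshness allows $\varrho_k=k/(2\kappa)$, with $\nu_k=CN/V$ for $k<\La^{23}$ and $\nu_k=0$ afterwards. Choosing $M'$ and then $R_2$ large, we obtain $H(x,s)\le\eta_1e^{|x-x_0|/\ell}$ for any prescribed constant $\eta_1>0$.

\emph{Step 3: the population grows.} Apply \eqref{eq:start} to $\cB_y$ to get a pair $(X_0^-,X_0)$ with $|X_0|\ge c_0N$. Let $f_k(x)$ be the total weight of the paths from $x$ with $M-k$ steps, each weighted by $\mu_T$, that stay in $B(x_0,R_1\ell)$ and end in $\cB_{y'}$. Take $A=\lceil\sqrt M\rceil$. By the central limit theorem, which is uniform by Lemmas~\ref{lem:spread}(i) and~\ref{lem:exact}, we have $f_0\ge c4^M$ within distance $2\ell$ of $\cB_y$, once $M$ and then $R_1$ are large. Fix $M$ with $cc_04^M\ge2$.

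Let $X_{k+1}$ consist of the nodes of $\bigcup_{v\in X_k}F_v$, one period later, that are in the epidemic and in $B(x_0,R_1\ell)$. Define $X_{k+1}^-$ as in Step 1. All these sets have size at most $C_M|X_0|$, and $f_k\le C_M$. By Lemmas~\ref{lem:conc} and~\ref{lem:loss},
\[\sum_{v\in X_{k+1}}f_{k+1}(x_v)\ge\sum_{v\in X_k}f_k(x_v)-C_M\big((e^{R_1}\eta_1+\delta)|X_0|+\La^8\big).\]
For small $\eta_1$ it follows that $\cB_{y'}$ holds at least $N$ nodes of $X_M$. So it is touched by time $t+(M+1)T$, a contradiction.
\end{proof}

\paragraph{Getting around the failures}
We return to the original epidemic and now measure time in periods. Let $\tau(y)$ be the time at which $\cB_y$ is touched, and $\tau_1(y)$ the first time it holds a node. Put
\[\tilde\tau=\min(\tau,\tau_1+D),\qquad\varphi(y)=\min_x\big(\tilde\tau(x)+\kappa|x-y|\big).\]
The function $\varphi\ge0$ is $\kappa$-Lipschitz, $\varphi(0)\le D$, and each $(y,\varphi(y)T)$ is fresh. Call $y$ a \emph{$0$-failure} if there is a failure at this point. Set $r_0=\La^{30}$, $\eps_k=2^{-k}/20$ and $r_{k+1}=10^7\eps_k^{-3}r_k$. Call $y$ a \emph{$(k+1)$-failure} if there are two $k$-failures within distance $r_{k+1}$ of $y$ and more than $10r_k$ apart. Paths in $\Z^d$ have steps of supremum norm $1$. The following deterministic lemma is proved in Appendix~\ref{app:B}.

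\begin{lemma}\label{lem:around}
Suppose that:
\begin{itemize}
\item[(a)] if $\varphi(x')>\varphi(x)+M'$ for a neighbour $x'$ of $x$, then $\varphi(x)\ge\varphi(g)+\kappa|x-g|$ for some $0$-failure $g$;
\item[(b)] every $g$ is joined to $0$ by a path on which $\varphi\le\varphi(g)+D$;
\item[(c)] for every $k$, there is no $k$-failure within distance $r_{k+1}$ of $0$.
\end{itemize}
Then $\max_{B(0,\rho)}\varphi\le D+2M'\rho$ for arbitrarily large $\rho$.
\end{lemma}

If the epidemic dies out, then $\varphi(y)-\kappa|y|$ is bounded below, which contradicts this conclusion. So it suffices to verify (a)--(c) with positive probability.

For (b), go straight from $g$ to a minimiser $x$ for $\varphi(g)$, and then follow the ancestors of the first node in $\cB_x$.

Condition (a) holds whenever a block is touched within $k_*+\La$ periods. Indeed, let $g$ be a minimiser for $\varphi(x)$, so that $\varphi(g)=\tilde\tau(g)$. Some neighbour $g'$ of $g$ has $\varphi(g')>\varphi(g)+M'$. This is the assumption if $g=x$. Otherwise take $g'$ one step closer to $x$, and note that $\varphi(g')=\varphi(g)+\kappa$. If $\varphi(g)=\tau(g)$, we have a failure of type (I). If $\varphi(g)=\tau_1(g)+D$ and $\tau_1(g)\ge k_*$, we have one of type (II). Finally, if $\tau_1(g)<k_*$, then $g$ and the early touched block are both within $\La^{20}$ of $0$, so $\varphi(g)<D$ and $\varphi(g)\neq\tau_1(g)+D$.

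By Lemma~\ref{lem:line}, it remains to show that (c) holds w.o.p. A $k$-failure within $r_{k+1}$ of $0$ yields $2^k$ failures, at blocks at least $r_0$ apart. Since $\varphi$ is Lipschitz and $\log r_j\le C(\log\La+j^2)$, there are at most $\La^{C2^k}$ possibilities for their places and times. Fix one of them.

Consider one of these points $(y,t)$, with $t\in[i\Delta,(i+1)\Delta)$ in steps. At time $\max(i-1,0)\Delta$, delete the nodes farther than $20L\Delta$ from the centre of $\cB_y$, keeping the history. Particles move by at most $L$ per step, so this does not affect the failure at $(y,t)$. Call the point \emph{tame} if the resulting state is tame or the original one. By Lemma~\ref{lem:fail}, a failure at a tame point has conditional probability at most $\exp(-\La^c)$. Points with the same $i$ use disjoint parts of the Poisson cloud, so they are conditionally independent. Windows whose indices differ by at least $3$ do not overlap. Hence any $n$ of our points are all tame and failing with probability at most $\exp(-\La^cn/3)$.

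Suppose instead that $n$ of the points are not tame. Then, in one of $\La^{Cn}$ ways, $n$ balls of radius $L$ each hold more than $K_0L^dT$ particles at prescribed times. A walk in one of these balls visits on average at most $C\sum_j2^jr_j^{-d/2}\le1/2$ later ones, so the number of balls it visits has a bounded exponential moment. By the exponential formula for Poisson processes, the event has probability at most $\La^{Cn}e^{-nL^dT}$ if $K_0$ is large.

At least half of the $2^k$ points are of the same kind. So (c) fails with probability at most $\sum_k(\La^Ce^{-\La^c})^{2^k}<\La^{-11}$. This proves Proposition~\ref{prop:surv}.\qed

\appendix
\section{Diffusive spreading}\label{app:A}
\begin{proof}[Proof of Lemma~\ref{lem:spread}]
Let $M_s(\vartheta)=\Eb\sum_{v\in E(s)}e^{\vartheta x_{v,1}}$, which is submultiplicative in $s$. Fix a large $n$. We show by induction on $s$ that, for large $L$,
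\begin{equation}\label{eq:mgf}
M_s(\pm1/\sigma_s)\le2z_s.
\end{equation}
For $s\le n$, \eqref{eq:close} gives $\mu_s=z_sp_s+O_n(\delta)$ in total variation, and displacements are at most $Ls$. So the left side is at most $e^{1/2}z_s+o(1)$.

Suppose that \eqref{eq:mgf} holds at times $s_1,\dots,s_k$, where $k\le n$, and let $s'=\sum s_i\le t$. Then $\mu_{s'}$ and $\mu_{s_1}*\dots*\mu_{s_k}$ have bounded exponential moments at scale $\max\sigma_{s_i}$, and they differ by $O_n(\delta)$. Hence
\begin{equation}\label{eq:add}
\sigma_{s'}^2=(1+o(1))\sum_i\sigma_{s_i}^2.
\end{equation}
For $s>n$, split $s$ into $n$ pieces $s_i$ that differ by at most $1$. By \eqref{eq:add} their variances are within a factor $3$ of each other, so $\sigma_{s_i}\le2\sigma_s/\sqrt n$. Expand the exponential over $F(s_i)$ using the symmetry of $\mu_{s_i}$, and bound the contribution of $E\setminus F$ by \eqref{eq:close} and Cauchy--Schwarz. This gives
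\[M_{s_i}(\pm1/\sigma_s)\le z_{s_i}\big(1+\sigma_{s_i}^2/(2\sigma_s^2)+Cn^{-3/2}\big)+o(1).\]
The product of these bounds is at most $z_s\exp(1/2+Cn^{-1/2})+o(1)\le2z_s$. This proves \eqref{eq:mgf}, and (ii) follows from \eqref{eq:add}.

Splitting $s$ into boundedly many pieces gives (i). Splitting it into a large fixed number of pieces and using Lyapunov's central limit theorem gives (iii), since the coordinates are uncorrelated by symmetry.

For (iv), let $q=d-\eps$ and $\phi_r(x)=(1+|x|/\sigma_r)^{-q}$. For a large integer $K$, and $r$ and $L$ large in terms of $K$, we claim that
\[\Eb\sum_{v\in E((K-1)r)}\phi_r(x+x_v)\le C_qK^{-q/2}\phi_{Kr}(x),\]
with $C_q$ independent of $K$. For $|x|\ge K\sigma_{Kr}$ this follows from (i) and (ii). For smaller $x$, \eqref{eq:close} and (iii) let us replace $x_v$ by a Gaussian. The claim then follows from the bound $\E|y+\mathcal N|^{-q}\le C_q(1+|y|)^{-q}$ for a standard Gaussian $\mathcal N$, valid since $q<d$.

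Iterate the claim backwards from time $s$ over the scales $K^ir\le s$, and bound the remaining initial stretch by $U\le C$. For large $K$ this gives $W_s(B(y,\sigma_r))\le C(r/s)^{d/2-\eps}$. Bounded $r$ costs only a constant. Taking a weighted geometric mean with the tail bound from (i) gives (iv).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
By Lemma~\ref{lem:spread}(ii), it suffices to treat a time $t\le T/2$. For a node $v$ of a free family $G$, let $\beta^G(v)$ be the conditional mean, given $\cF_{t_v}$, of $\sum_q(x_q-x_v)$, summed over its descendants $q\in G(t)$. We claim that, for $n\le t$,
\begin{equation}\label{eq:drift}
\E\sum_{v\in F(n)}|\beta^F(v)|\le C\sqrt L.
\end{equation}
Given this, expand the square of a coordinate of $x_q$, for $q\in F(t)$, as a sum over pairs of steps. The products of step $n$ with all later steps contribute $O(L^{3/2})$, by \eqref{eq:drift}. The square of step $n$ contributes $z_nz_{t-n}L(L+1)/3+O(\delta L^2)$, by \eqref{eq:value} and Lemma~\ref{lem:pairs}, since a step is independent of whether its node is blocked. As $z_nz_{t-n}=z_t+O(\delta)$, the lemma follows.

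To prove \eqref{eq:drift}, put $v$ in the environment formed by the rest of $G$. By symmetry $\beta^{F_v}(v)=0$. So, in conditional mean,
\[|\beta^G(v)|\le\sum_{u\text{ killed}}\big(|\beta^{F_v}(u)|+CL(t_u-t_v)\big)+\sum_{u\text{ revived}}\big(|\beta^G(u)|+CL(t_u-t_v)\big).\]
Iterating produces a forest of \emph{visits}. Its roots are the pairs $(v,F)$ with $v\in F(n)$. The successors of $(v,G)$ are $(u,F_v)$ for killed $u$ and $(u,G)$ for revived $u$. No node is visited twice.

Use \eqref{eq:int} up to time $2t$, with the weight $\omega(s)=1+\min(s-t_v,2t-s)$, and bound the external conflicts by Lemma~\ref{lem:pairs}. In conditional mean,
\begin{equation}\label{eq:age}
\sum_{\text{successors }u}(t_u-t_v)\le C(\Psi^G(v)+\delta).
\end{equation}
On average, a visit has at most $C$ successors and at most $\delta$ revived ones. By Lemma~\ref{lem:aim} and \eqref{eq:age}, it has at most $C\delta$ second-generation successors. So every visit has at most $C$ later visits on average. By Lemma~\ref{lem:pairs}, the mean number of non-root visits is at most $C\delta$.

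Let $Z<\infty$ be the mean of the sum of $t_u-t_v$ over all edges of the forest. The left side of \eqref{eq:drift} is at most $CLZ$, and the mean of $\sum(t_u-n)$ over all visits is at most $CZ$. By \eqref{eq:age}, $Z\le C\delta+C\,\E\sum\Psi^G(u)$, summed over all visits $(u,G)$. Roots and killed nodes contribute at most $C\delta$ to the last sum, by Lemmas~\ref{lem:pairs} and~\ref{lem:aim}.

For revived nodes use $\Psi^G(u)\le C\rho(u)^{13}$, with crowding measured in $G$. For each family $G$ that occurs, Lemma~\ref{lem:crowd} shows that all its nodes with $t_u>n$ and $\rho(u)>R_*(t_u-n)^{1/26}$ together contribute at most $\delta$ on average. At most $C$ families occur on average. By Cauchy--Schwarz, the remaining revived nodes contribute at most $CR_*^{13}\sqrt{\delta Z}$. Hence $Z\le C\delta+CR_*^{13}\sqrt{\delta Z}$. This gives $Z\le CR_*^{26}\delta\le CL^{-1/2}$, which proves \eqref{eq:drift}.
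\end{proof}

\section{Encircling the failures}\label{app:B}
\begin{proof}[Proof of Lemma~\ref{lem:around}]
Set $\rho_0=1$, $c_0=M'$, $\kappa_0=\kappa$, and
\[\rho_{k+1}=10^5r_k/\eps_k,\qquad c_{k+1}=c_k+\eps_kM'\le1.1M',\qquad\kappa_{k+1}=\kappa_k-\eps_k\kappa\ge0.9\kappa.\]
Let $\cV_k$ be the set of $x$ with $\max_{B(x,\rho_k)}\varphi>\varphi(x)+c_k\rho_k$. We prove by induction that
\begin{equation}\label{eq:shadow}
\text{for every $x\in\cV_k$ there is a $k$-failure $g$ with }\varphi(x)\ge\varphi(g)+\kappa_k|x-g|.
\end{equation}
Since $\varphi(0)\le D$, this and (c) give $0\notin\cV_k$ for all $k$, which is the conclusion. For $k=0$, \eqref{eq:shadow} is (a).

Assume \eqref{eq:shadow} for $k$, and write $\rho=\rho_{k+1}$. Given $x_0\in\cV_{k+1}$, let $x\in\cV_{k+1}$ minimise $\varphi(x)+\kappa_{k+1}|x-x_0|$. It suffices to show that $x$ is a $(k+1)$-failure. By minimality, $\varphi(x)\le\varphi(x')+\kappa_{k+1}|x-x'|$ for all $x'\in\cV_{k+1}$. From any $g$, walk straight to $x$ in strides of length $\rho$ until a point of $\cV_{k+1}$ is reached. This shows that $\varphi(x)\le\varphi(g)+\kappa_{k+1}|x-g|+\kappa\rho$.

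Now let $z\in\cV_k\cap B(x,\varrho)$ with $\varrho\ge\rho$, and let $g$ be given by \eqref{eq:shadow} for $z$. Then $\varphi(x)\ge\varphi(g)+\kappa_k|x-g|-2\kappa\varrho$. Comparing the two inequalities gives
\begin{equation}\label{eq:near}
|x-g|\le3\varrho/\eps_k.
\end{equation}

Suppose that $x$ is not a $(k+1)$-failure, and put $b=100r_k$. We claim that $\cV_k\cap B(x,\rho)$ lies in a ball of radius $b$. If it is non-empty, \eqref{eq:near} gives a $k$-failure $g_0$ within $3\rho/\eps_k$ of $x$. The ball $B'=B(g_0,4\rho/\eps_k)$ contains $B(x,\rho)$. By \eqref{eq:near}, the failure attached to any $z\in\cV_k\cap B'$ is within $r_{k+1}$ of $x$, hence within $10r_k$ of $g_0$. Therefore
\begin{equation}\label{eq:late}
\varphi(z)\ge\varphi(g_0)+0.7\kappa|z-g_0|\qquad\text{for all }z\in\cV_k\cap B'\text{ with }|z-g_0|\ge b.
\end{equation}

By (b) and (c), the sphere of radius $b$ about $g_0$ contains a point where $\varphi\le\varphi(g_0)+D$. From that point, any $z\in B'$ with $|z-g_0|\ge b$ can be reached by going along the sphere and then outwards, in such a way that each point $z'$ of the path is reached after at most $6|z'-g_0|$ steps. Follow this path in strides of length $\rho_k$. Inductively, each point $z'$ reached satisfies
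\[\varphi(z')\le\varphi(g_0)+D+c_k(6|z'-g_0|+\rho_k)<\varphi(g_0)+0.7\kappa|z'-g_0|,\]
so it is not in $\cV_k$, by \eqref{eq:late}. In particular $z\notin\cV_k$, which proves the claim.

Finally, walk straight from $x$ to any $z\in B(x,\rho)$ in strides of length $\rho_k$. Use the Lipschitz bound for the strides that start in the ball of radius $b$. We get
\[\varphi(z)\le\varphi(x)+c_k(\rho+\rho_k)+\kappa(2b+\rho_k)\le\varphi(x)+c_{k+1}\rho,\]
which contradicts $x\in\cV_{k+1}$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AN} M.~Aizenman and C.~M.~Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. \textbf{36} (1984).
\bibitem{AMP} O.~S.~M.~Alves, F.~P.~Machado and S.~Yu.~Popov, \emph{Phase transition for the frog model}, Electron. J. Probab. \textbf{7} (2002).
\bibitem{CS} E.~Candellero and A.~Stauffer, \emph{First passage percolation in hostile environment is not monotone}, Electron. J. Probab. \textbf{29} (2024).
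\bibitem{CC} E.~A.~Carlen and D.~Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. \textbf{19} (2009).
\bibitem{DS23} D.~Dauvergne and A.~Sly, \emph{Spread of infections in a heterogeneous moving population}, arXiv:2105.11947.
\bibitem{DS22} D.~Dauvergne and A.~Sly, \emph{The SIR model in a moving population: propagation of infection and herd immunity}, arXiv:2209.06037.
\bibitem{DO} S.~Deng and G.~\'Odor, \emph{Critical behavior of the diffusive susceptible-infected-recovered model}, arXiv:2208.12038.
\bibitem{DP} H.~Duminil-Copin and R.~Panis, \emph{An alternative approach for the mean-field behaviour of spread-out Bernoulli percolation in dimensions $d>6$}, arXiv:2410.03647.
\bibitem{ET} P.~Erd\H os and P.~Tetali, \emph{Representations of integers as the sum of $k$ terms}, Random Structures Algorithms \textbf{1} (1990).
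\bibitem{GL} G.~R.~Grimmett and Z.~Li, \emph{Brownian snails with removal: epidemics in diffusing populations}, Electron. J. Probab. \textbf{27} (2022).
\bibitem{HS} T.~Hara and G.~Slade, \emph{Mean-field critical behaviour for percolation in high dimensions}, Comm. Math. Phys. \textbf{128} (1990).
\bibitem{HL} I.~Hartarsky and L.~Lichev, \emph{Brownian snails with removal die out in one dimension}, Electron. Commun. Probab. \textbf{28} (2023).
\bibitem{KS05} H.~Kesten and V.~Sidoravicius, \emph{The spread of a rumor or infection in a moving population}, Ann. Probab. \textbf{33} (2005).
\bibitem{KS08} H.~Kesten and V.~Sidoravicius, \emph{A shape theorem for the spread of an infection}, Ann. of Math. \textbf{167} (2008).
\bibitem{Kuu} K.~Kuulasmaa, \emph{The spatial general epidemic and locally dependent random graphs}, J. Appl. Probab. \textbf{19} (1982).
\bibitem{SA1} A.~Sepehri and M.~Afshar, \emph{Survival, propagation, and herd immunity in Brownian SIR epidemics}, arXiv:2612.10581.
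\bibitem{SA2} A.~Sepehri and M.~Afshar, \emph{History laws, susceptible depletion, and comparison principles in Brownian SIR epidemics}, arXiv:2612.11572.
\bibitem{SS} V.~Sidoravicius and A.~Stauffer, \emph{Multi-particle diffusion limited aggregation}, Invent. Math. \textbf{218} (2019).
\end{thebibliography}
\end{document}
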